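\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zl}{\mathbb Z_{(p)}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\uX}{\underline X}
\newcommand{\uBP}{\underline{BP}}
\newcommand{\CP}{\mathbb CP}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Prim}{Prim}
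\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}
\begin{abstract}
Let $p$ be an odd prime. We show that the Dieudonn\'e modules of the Morava $K$-theories of the spaces in an $\Omega$-spectrum $X$ form a homology theory in $X$, from which the Hopf algebra $K(n)_*\Omega^\infty X$ can be recovered. We compute the Brown--Peterson homology of the representing spectrum in terms of homomorphisms of formal group laws whose derivative is killed by $p$. For every infinite loop space this gives a spectral sequence with $n+1$ columns, which starts from the comodule $BP_*X$ and converges to the Dieudonn\'e module. For large classes of spectra it collapses to a closed formula. The $p$-divisible groups of Eilenberg--Mac Lane spaces appear as a special case.
\end{abstract}
\title{The Morava $K$-theory of infinite loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
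\maketitle

\section{Introduction}
Formal groups of higher dimension enter topology through the Morava $K$-theory of $H$-spaces. At an odd prime, $K(n)_*\Omega^\infty X$ is a bicommutative Hopf algebra for every spectrum $X$. Apart from an exterior factor and the group algebra of $\pi_0X$, it is equivalent to a Dieudonn\'e module. For Eilenberg--Mac Lane spectra these Hopf algebras were calculated by Ravenel and Wilson \cite{RW2}. Buchstaber and Lazarev \cite{BL} described their Dieudonn\'e modules as exterior powers and determined the structure of the resulting $p$-divisible groups, and Hopkins and Lurie \cite{HL} lifted this picture to Lubin--Tate theory. Behind these results stands a general problem: to express the Dieudonn\'e module of $K(n)_*\Omega^\infty X$ through stable invariants of an \emph{arbitrary} spectrum $X$. That problem is the subject of this paper.

Answers are known for spectra of special shapes. They include $MU$ and $BP$ \cite{RW1}, the spectrum $K(n)$ itself \cite{Wi2}, Landweber exact spectra \cite{HH}, finite Postnikov systems \cite{HRW}, various quotients of $BP$ \cite{RWY,KW}, and spheres and many suspension spectra \cite{Ka1,Ka2}. Bousfield \cite{Bo1} treated the case $n=1$ under torsion-freeness assumptions. Kuhn \cite{Ku} treated sufficiently connected spectra whose telescopic homology vanishes at the heights $1,\ldots,n-1$. For ordinary homology there is a general theorem of Goerss \cite{Go}, who showed that the Dieudonn\'e module of $H_*(\Omega^\infty X;\F)$ is governed by the Brown--Gitler spectra.

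We prove that the Dieudonn\'e modules of the Morava $K$-theories of the spaces $\Omega^\infty\Sigma^jX$ are the groups of a homology theory $B_*(X)$, and we compute this theory in terms of $BP_*X$. The answer involves one explicit ring. Let $\Phi$ be a lift to $\Zl$ of the formal group law of $K(n)$, let $G$ be the formal group law of $BP$, put $w(t)=\sum_{i\geq1}w_it^i$, and define
\[\cO=BP_*[w_1,w_2,\ldots]\big/\big(\,w(x+_\Phi y)=w(x)+_Gw(y),\ \ pw_1=0\,\big).\]
Then $BP_*B$ is the ideal $\cM=(w_1,w_2,\ldots)$ of $\cO$, and the Verschiebung acts by $w(t)\mapsto w(t^p)$. For connective $X$, the left derived functors of the comodule primitives of $\cM\otimes_{BP_*}BP_*X$ form the $E^2$-term of a spectral sequence converging to the Dieudonn\'e module of $K(n)_*\Omega^\infty X$. Only the derived functors of orders $0,1,\ldots,n$ can be nonzero.

We do not determine the differentials in general, but they vanish in two broad situations. If $p,v_1,\ldots,v_{n-1}$ is a regular sequence on $BP_*X$, the Dieudonn\'e module is just the group of primitives. This shows, for example, that the Morava $K$-theory of the stable mapping class group is even and has no nilpotent elements. If $n<2p-2$ and $X$ is simply connected with $BP_*X$ in a single residue class of degrees modulo $2p-2$, then $K(n)_*\Omega^\infty X$ is given by a formula in the comodule $BP_*X$. We also find that a map of connective spectra of Adams--Novikov filtration greater than $n$ is trivial on the Morava $K$-theory of the base components of their infinite loop spaces.

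Two earlier calculations are used: the Hopf ring of $BP$ \cite{Wi1,RW1}, and the theorem of Kashiwabara that the Morava $K$-theory of $\Omega^\infty_0\Sigma^\infty S^{2k}$ is polynomial \cite{Ka1,St}. Exactness statements for the Morava $K$-theory of fibrations were obtained from the bar spectral sequence, under additional hypotheses, in \cite{HRW,Bo1}, and our proof of exactness develops that method. The idea of representing a Dieudonn\'e module functor by a spectrum is due to Goerss \cite{Go}, as is the idea of writing the Ravenel--Wilson relations as identities between power series over a Dieudonn\'e module.

Section 2 contains what we need from Dieudonn\'e theory. In Sections 3 and 4 we analyse the bar spectral sequence and construct $B$. Sections 5 and 6 introduce $\cO$ and identify $BP_*B$. In Sections 7 and 8 we prove two vanishing theorems for $\cM$, one for $\Tor$ and one for $\Ext$. The derived functors are defined in Section 9, and Section 10 gives the main theorems and examples.

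\subsection{Notation and conventions}
We fix an odd prime $p$ and an integer $n\geq1$. As in \cite{BL} we set $v_n=1$ in Morava $K$-theory, and write $K_*Y=K(n)_*Y\otimes_{K(n)_*}\F$. This is graded by $\Z/2(p^n-1)$, but outside the proof of Theorem \ref{sparse} only the parity matters. Hopf algebras are $\Z/2$-graded, defined over $\F$, and commutative and cocommutative in the graded sense. A Hopf algebra is \emph{even} if it has no nonzero odd elements. The primitives and indecomposables of $H$ are $PH$ and $QH$. Exterior and divided power Hopf algebras are denoted by $\Lambda$ and $\Gamma$.

For a spectrum $X$ we put $\uX_j=\Omega^\infty\Sigma^jX$ and let $\uX'_j$ be its base component. We call $X$ connective if $\pi_iX=0$ for $i<0$. A comodule is a graded $BP_*BP$-comodule. We write $\Ext^{s,t}(N)=\Ext^{s,t}_{BP_*BP}(BP_*,N)$ and $\Prim_t(N)=\Ext^{0,t}(N)$. Hopf algebras are tensored over $\F$, and $BP_*$-modules over $BP_*$.

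\section{Dieudonn\'e modules and logarithms}
Hopf algebras form an abelian category, and a Hopf algebra is flat over each of its Hopf subalgebras. Since $p$ is odd there is a natural decomposition
\begin{equation}\label{split}
H\cong H^\ev\otimes\Lambda(P^\odd H),\qquad P^\odd H\cong Q^\odd H,
\end{equation}
with $H^\ev$ even. See \cite{DG,Bo2,HRW} for these facts.

For a commutative ring $A$ let $CW(A)$ be the direct limit of the groups of truncated Witt vectors along the Verschiebung. Its elements are sequences $(\ldots,a_{-2},a_{-1},a_0)$ with almost all entries zero, and the ghost map
\begin{equation}\label{ghost}
CW(A)\rightarrow A[1/p],\qquad(\ldots,a_{-1},a_0)\mapsto\sum_ip^{-i}a_{-i}^{p^i}
\end{equation}
is additive. The Dieudonn\'e module of an even Hopf algebra $H$ is
\[\cF(H)=\{u\in CW(H):\ \Delta u=u\otimes1+1\otimes u\ \text{ in }CW(H\otimes H)\}.\]
The operator $F$ raises all entries to the $p$th power, and $V$ deletes the last entry. They are induced by the Frobenius and the Verschiebung of $H$, and $FV=VF=p$. We call $H$ \emph{irreducible} if it is irreducible as a coalgebra.

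\begin{theorem}[{\cite[Ch. V]{DG}}]\label{dieu}
The functor $\cF$ is an equivalence from irreducible even Hopf algebras to modules over $\Z_p[F,V]/(FV-p)$ on which $V$ is locally nilpotent. Taking the last entry gives isomorphisms $\ker V\cong PH$ and $\coker F\cong QH$.
\end{theorem}
In particular $Q$ is exact on irreducible even Hopf algebras with trivial Frobenius.

Let $t=(t_1,\ldots,t_d)$. A series $g\in H[[t]]$ is \emph{group-like} if $g(0)=1$ and $\Delta g=g\otimes g$. The following construction is an elementary form of the relation between covectors and logarithms in \cite{Fo}.

\begin{lemma}\label{log}
Let $H$ be irreducible and even. To each group-like $g\in H[[t]]$ one can assign a series $\lambda(g)\in\cF(H)[[t]]$ without constant term, naturally in $H$, so that:
\begin{enumerate}
\item $\lambda(gg')=\lambda(g)+\lambda(g')$;
\item $\lambda$ commutes with the substitution for the $t_i$ of power series over $\Zl$ without constant terms;
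\item $V\lambda(g)(t_1,\ldots,t_d)=\lambda(g)(t_1^p,\ldots,t_d^p)$;
\item $\lambda(g)$ and $g-1$ have the same image in $QH[[t]]$;
\item if $g-1$ has no terms of degree less than $k$, then neither has $\lambda(g)$;
\item if $g\equiv1$ modulo $t_1$, then the terms of $\lambda(g)$ and of $g$ which are linear in $t_1$ agree under $\ker V\cong PH$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E(z)=\exp(\sum_iz^{p^i}/p^i)$ be the Artin--Hasse series. Over any commutative $\Zl$-algebra $A$, a series $g$ with $g(0)=1$ is uniquely a product $\prod_{\alpha\neq0}E(a_\alpha t^\alpha)$. Put
\[\lambda(g)=\sum_{\alpha\neq0}(\ldots,a_{\alpha/p^2},a_{\alpha/p},a_\alpha)\,t^\alpha\in CW(A)[[t]],\]
where entries with nonintegral multi-index are zero. The map (\ref{ghost}) takes $\lambda(g)$ to $\log g$. If $A$ is a polynomial ring over $\Zl$, then (\ref{ghost}) induces an injection $CW(A/p)\rightarrow A[1/p]/pA$. So (1) and (2) hold over $A/p$, because they hold for $\log$. Every $\F$-algebra is a quotient of such an $A/p$, so they hold over all $\F$-algebras.

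If $g$ is group-like, then (1) for $H\otimes H$ shows that the coefficients of $\lambda(g)$ lie in $\cF(H)$. Properties (3)--(6) are read off from the formula.
\end{proof}

\section{The bar spectral sequence}
Let $X'\rightarrow X\rightarrow X''$ be a cofibration of connective spectra, and let $H',H,H''$ be the Morava $K$-theories of their zeroth spaces. Let $N$ and $C$ be the kernel and cokernel of the map of Hopf algebras $H'\rightarrow H$. The bar construction gives a strongly convergent spectral sequence of Hopf algebras
\[E^2_s=\Tor_s^{H'}(H,\F)\Longrightarrow H'',\]
cf. \cite{RW2,HRW}. We call $s$ the filtration. Parity always means total parity. The differential $d^r$ is odd, lowers the filtration by $r$, and is both a derivation and a coderivation.

\begin{prop}\label{bar}
For each $r\geq2$ there is a decomposition of Hopf algebras
\[E^r=C^\ev\otimes A^r\otimes\Lambda(U^r)\]
with the following properties.
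\begin{enumerate}
\item $U^r$ is odd and lies in filtrations $0$ and $1$.
\item $A^r$ is even, is connected with respect to the filtration, and has trivial Frobenius.
\item $V:(QA^r)_{ps}\rightarrow(QA^r)_s$ is onto for all $s\geq r$.
\end{enumerate}
Moreover $U^{r+1}$ is a quotient of $U^r$, and $A^{r+1}$ is a Hopf subalgebra of $A^r$ which agrees with it in filtrations less than $r$.
\end{prop}
\begin{proof}
Since $H'$ is flat over $N$ and $H$ is flat over the image of $H'$, multiplication gives an isomorphism of Hopf algebras $C\otimes\Tor^N(\F,\F)\cong E^2$. Write $N$ as a filtered union of finitely generated Hopf subalgebras. Each of them is the tensor product of an exterior algebra on odd generators $y_k$ with the coordinate ring of a group scheme of finite type. The completion of that ring at the identity has the form $\F[[x_1,\ldots,x_a]]/(x_1^{p^{e_1}},\ldots,x_b^{p^{e_b}})$ with $b\leq a$, see \cite{DG}. The corresponding $\Tor$ is therefore
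\[\Lambda(\sigma x_1,\ldots,\sigma x_a)\otimes\Gamma(\tau_1,\ldots,\tau_b)\otimes\Gamma(\sigma y_k).\]
Here the $\sigma x_i$ are odd of filtration $1$, the $\tau_i$ are even of filtration $2$, and the $\sigma y_k$ are even of filtration $1$. A divided power algebra has trivial Frobenius and surjective Verschiebung. Passing to the direct limit, we obtain (1)--(3) for $r=2$.

Assume (1)--(3) for $r$, and write $A,U,d$ for $A^r,U^r,d^r$. For reasons of filtration $d$ vanishes on $C^\ev$ and on $U$. For $a\in A$ put
\[\delta(a)=\sum\chi(a^{(1)})\,d(a^{(2)}),\qquad\text{so that}\qquad d(a)=\sum a^{(1)}\delta(a^{(2)}),\]
where $\chi$ is the antipode. As $d$ is a coderivation and $A$ is cocommutative, $\delta(a)$ is primitive. It is also odd, so it lies in $U$. As $d$ is a derivation, $\delta$ factors through $QA$.

Let $U'\subset U$ be the image of $\delta$. Let $T$ be an even copy of $U'$ with the filtration raised by $r$, so that $T$ lies in filtrations $r$ and $r+1$. There is a unique map of Hopf algebras $\phi:A\rightarrow\Gamma(T)$ whose component in $T$ is $\delta$.

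We claim that $\phi$ is onto. We have $Q\Gamma(T)=\bigoplus_{j\geq0}T^{(j)}$, where $T^{(j)}$ is spanned by the $p^j$th divided powers. It lies in filtrations $p^jr$ and $p^j(r+1)$, and these filtrations are distinct for distinct $j$. The map $V^j:T^{(j)}\rightarrow T$ is bijective. A given element of $T$ of filtration $s$ has the form $\delta(a)$ with $a\in(QA)_s$, and (3) gives $a'\in(QA)_{p^js}$ with $V^ja'=a$. Then $\phi(a')$ is the corresponding element of $T^{(j)}$. So $\phi$ is onto on indecomposables, which proves the claim.

Let $A'$ be the Hopf kernel of $\phi$. It agrees with $A$ in filtrations less than $r$. By \cite{MM} we have $A\cong A'\otimes\Gamma(T)$ as a $\Gamma(T)$-comodule. The differential of $A\otimes\Lambda(U')$ depends only on this comodule structure. So this complex is the tensor product of $A'$ with the Koszul complex $\Gamma(T)\otimes\Lambda(U')$, whose homology is $\F$. Hence
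\[E^{r+1}=C^\ev\otimes A'\otimes\Lambda(U/U'),\]
and (1) and (2) hold for $r+1$.

Finally, by (2) the sequence $0\rightarrow QA'\rightarrow QA\rightarrow Q\Gamma(T)\rightarrow0$ is exact. For $s\geq r$ we have $ps>r+1$, so $V$ is injective on $Q\Gamma(T)_{ps}$. Thus any $V$-preimage in $(QA)_{ps}$ of an element of $(QA')_s$ lies in $QA'$. This proves (3) for $r+1$.
\end{proof}

It follows that $E^\infty=C^\ev\otimes A^\infty\otimes\Lambda(U^\infty)$, where $A^\infty=\bigcap A^r$ and $U^\infty$ is a quotient of $U^2$. The part of filtration $0$ is the image of $H$ in $H''$, and it contains $C^\ev$. This gives the following.

\begin{cor}\label{exact}
The sequence $H'^{\,\ev}\rightarrow H^\ev\rightarrow H''^{\,\ev}$ is exact.
\end{cor}

\section{The homology theory $B$}
The Morava $K$-theory of a connected space is an irreducible coalgebra, since this holds for finite complexes. There is also a natural splitting $K_*\uX_j=\F[\pi_{-j}X]\otimes K_*\uX'_j$.

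\begin{defi}
For a spectrum $X$ and an integer $j$ put $B_{-j}(X)=\cF\big((K_*\uX'_j)^\ev\big)$.
\end{defi}

\begin{theorem}\label{homology}
The functor $B_*$ is a homology theory on the category of all spectra, with values in Dieudonn\'e modules.
\end{theorem}
\begin{proof}
By definition $B_k(\Sigma X)=B_{k-1}(X)$. The functor $B_0$ preserves finite sums and filtered homotopy colimits. Let $X'\rightarrow X\rightarrow X''$ be a cofibration. The cofibre of the map of connective covers of $X'$ and $X$ maps to $X''$ by an isomorphism on positive homotopy groups. So to prove exactness at $B_0(X)$ we may assume that all three spectra are connective. The irreducible parts form a direct factor of the exact sequence of Corollary \ref{exact}, and $\cF$ is exact.
\end{proof}

By \cite{Ad} this theory is represented by a spectrum, also denoted by $B$, and $F$ and $V$ are represented by self-maps of $B$. The groups $B_k(X)$ are $p$-torsion. We may therefore localize all spectra at $p$.

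We now recover the exterior factor in (\ref{split}). Let $\sigma:QK_*\uX_j\rightarrow PK_*\uX'_{j+1}$ be the homology suspension. By Theorem \ref{dieu} we have $Q^\ev K_*\uX_{-k}=\pi_k(X)/p\oplus B_k(X)/F$, and $P^\ev K_*\uX'_{2-k}$ is the kernel of $V$ on $B_{k-2}(X)$. Thus $\sigma^2$ defines a natural map
\[e:\pi_k(X)\oplus B_k(X)\rightarrow B_{k-2}(X).\]

\begin{prop}\label{oddpart}
The suspension identifies $P^\odd K_*\uX'_j$ with the image of $e$ in $B_{-j-1}(X)$.
\end{prop}
\begin{proof}
Apply Proposition \ref{bar} to the path fibration over $\uX'_j$. Here $C=\F$ and $N=K_*\uX_{j-1}$. The algebra $E^\infty$ is generated by even elements and by odd elements of filtration $1$. So $Q^\odd K_*\uX'_j$ is spanned by suspensions, and by (\ref{split}) the map $\sigma:Q^\ev K_*\uX_{j-1}\rightarrow P^\odd K_*\uX'_j$ is onto.

For the path fibration over $\uX'_{j+1}$ we have $Q^\odd K_*\uX_j\cong(A^2)_1=(A^\infty)_1$. So $\sigma$ is injective on $Q^\odd K_*\uX_j\cong P^\odd K_*\uX'_j$.
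\end{proof}

\begin{lemma}\label{poly}
Suppose that $\pi_{-1}X=0$, that $\pi_0X$ is torsion-free, and that $K_*\uX'_0$ is polynomial on even generators. Then $B_{-1}(X)=0$, and $\sigma^2:QK_*\uX_0\rightarrow PK_*\uX'_2$ is an isomorphism.
\end{lemma}
\begin{proof}
Put $Q=QK_*\uX_0$. The bar spectral sequence for $\uX_1$ has $E^2=\Lambda(\sigma Q)$. It is generated in filtration $1$, so it collapses and $K_*\uX_1=\Lambda(\sigma Q)$. The one for $\uX'_2$ then has $E^2=\Gamma(\sigma^2Q)$, and it collapses because it is even. The primitives of $\Gamma(\sigma^2Q)$ all have filtration $1$, so $PK_*\uX'_2=\sigma^2Q$.
\end{proof}

\section{Homomorphisms whose derivative is killed by $p$}
Let $G$ be the formal group law of $BP$. Let $\Phi$ be the law over $\Zl$ obtained from it by sending $v_n$ to $1$ and the other $v_i$, $i\geq1$, to $0$. Modulo $p$ this is the formal group law of $K$, and its $p$-series is $x^{p^n}$.

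\begin{defi}
Put $w(t)=\sum_{i\geq1}w_it^i$, where each $w_i$ has degree $-2$. The ring $\cO$ is the quotient of $BP_*[w_1,w_2,\ldots]$ by the relations
\begin{equation}\label{rel}
w(x+_\Phi y)=w(x)+_Gw(y),\qquad pw_1=0.
\end{equation}
The ideal of $\cO$ generated by all the $w_i$ is denoted by $\cM$.
\end{defi}

A strict isomorphism $f:G\rightarrow G'$ carries $w$ to $f\circ w$, which is a homomorphism with the same linear term. This makes $\cO$ a comodule algebra, in which $w(t)$ transforms like the orientation class in $BP^2(\CP^\infty)$. The element $w_1$ is primitive, and $\cO=BP_*\oplus\cM$ as a comodule.

\begin{prop}\label{ring}
The formula $Vw(t)=w(t^p)$ defines a surjective endomorphism $V$ of the comodule algebra $\cO$, with kernel $w_1\cO$. The formula $F(Va)=pa$ defines an endomorphism $F$ of the comodule $\cO$. With these operators $\cM$ is a Dieudonn\'e module on which $V$ is surjective and locally nilpotent.
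\end{prop}
\begin{proof}
The series $(x+_\Phi y)^p$ and $x^p+_\Phi y^p$ are congruent modulo $p$. So their $i$th powers are congruent modulo $pi$. Hence for any series $u=\sum u_it^i$ with $pi\,u_i=0$ for all $i$ we have
\begin{equation}\label{frob}
u\big((x+_\Phi y)^p\big)=u(x^p+_\Phi y^p).
\end{equation}
Differentiating (\ref{rel}) with respect to $y$ at $y=0$ shows that $iw_i\in w_1\cO$. So $pi\,w_i=0$, and (\ref{frob}) shows that $w(t^p)$ satisfies the relations (\ref{rel}). Thus $V$ is well defined. It commutes with the coaction, and it is onto because $Vw_{pi}=w_i$.

In $\cO/w_1\cO$ we have $iw_i=0$. So there $w(t)=u(t^p)$, where $u_i=w_{pi}$ satisfies $pi\,u_i=0$. By (\ref{frob}) the series $u$ satisfies (\ref{rel}). The resulting map $\cO\rightarrow\cO/w_1\cO$ is inverse to the map induced by $V$. This identifies the kernel.

Since $p$ kills this kernel, $F$ is well defined, and $FV=VF=p$. Each $w_i$ is killed by a power of $V$, which gives the last assertion.
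\end{proof}

\section{The Brown--Peterson homology of $B$}
Let $x\in BP^2(\CP^\infty)$ and $t\in K^*(\CP^\infty)$ be the orientations. Let $\beta_i\in K_*\CP^\infty$ be dual to $t^i$, and put $\bar w_i=x_*\beta_i\in K_*\uBP_2$. The multiplication of $BP$ induces a product $\circ$ on $\bigoplus_kQK_*\uBP_{2k}$, and the double suspension is $\circ$-multiplication by $\bar w_1$. We use the following form of the theorems of Wilson and Ravenel--Wilson.

\begin{theorem}[\cite{Wi1,RW1}, see also \cite{BJW}]\label{RW}
Each $K_*\uBP'_{2k}$ is a polynomial algebra on even generators. The assignment $w_i\mapsto\bar w_i$ defines an isomorphism of $BP_*$-algebras $\cO/p\cong\bigoplus_kQK_*\uBP_{2k}$.
\end{theorem}

The second assertion is the Ravenel--Wilson presentation of the Hopf ring, reduced modulo decomposables. We now lift it to Dieudonn\'e modules.

\begin{theorem}\label{BP}
There is an isomorphism of comodules $\theta:\cM\rightarrow B_*(BP)$ commuting with $F$ and $V$. Under it the operation $e$ on $B_*(BP)$ becomes multiplication by $w_1$.
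\end{theorem}
\begin{proof}
Both sides vanish in odd degrees, the right side by Lemma \ref{poly}.

A reduced class $c\in BP^{2k}((\CP^\infty)^d)$ is a power series $c(x_1,\ldots,x_d)$. It is also a map $(\CP^\infty)^d\rightarrow\uBP'_{2k}$, and so determines a group-like series $g_c=\sum_\alpha c_*(\beta_\alpha)t^\alpha$. Put
\[\ell(c)=\lambda(g_c)\in B_{-2k}(BP)[[t_1,\ldots,t_d]].\]
By Lemma \ref{log}, $\ell$ is additive and continuous. It turns pullback along a based map of products of copies of $\CP^\infty$ into the corresponding substitution in the $t_i$. By naturality it commutes with all stable operations of $BP$, and in particular it is $BP_*$-linear.

The series $\ell(x_1\cdots x_d)$ is symmetric and vanishes when any $t_i$ is set to zero. So we can define a $BP_*$-linear map $\theta$ on the augmentation ideal of the polynomial ring $BP_*[w_1,w_2,\ldots]$ by
\[\theta\big(w(t_1)\cdots w(t_d)\big)=\ell(x_1\cdots x_d),\qquad d\geq1.\]
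Every monomial is a pullback of some $x_1\cdots x_d$ along a map built from diagonals and projections. By linearity and continuity,
\begin{equation}\label{ell}
\ell(c)=\theta\big(c(w(t_1),\ldots,w(t_d))\big)\qquad\text{for all }c.
\end{equation}

Pull back $xx_1\cdots x_d$, where $d\geq0$, along the multiplication of $\CP^\infty$ in the variable $x$. Then (\ref{ell}) gives
\[\theta\big(w(t+_\Phi t')\,w(t_1)\cdots w(t_d)\big)=\theta\big((w(t)+_Gw(t'))\,w(t_1)\cdots w(t_d)\big).\]
Lemma \ref{log}(3) gives $V\theta=\theta V$, where $V$ acts on the polynomial ring by $w(t)\mapsto w(t^p)$. In particular $p\,\theta(w_1a)=FV\theta(w_1a)=0$ for all $a$. So $\theta$ kills the ideal of relations (\ref{rel}) and is defined on $\cM$. It commutes with $F$ because $V$ is onto. By (\ref{ell}) it commutes with the stable operations, so it is a map of comodules.

Write $\bar a$ for the image of $a\in\cO$ under Theorem \ref{RW}. Lemma \ref{log}(6) shows that
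\begin{equation}\label{susp}
\theta(w_1a)=\bar w_1\circ\bar a=\sigma^2(\bar a).
\end{equation}
By Theorem \ref{RW} and Lemma \ref{poly}, the composite
\[\cO/p\xrightarrow{\ w_1\ }w_1\cO\xrightarrow{\ \theta\ }\bigoplus_kPK_*\uBP'_{2k}\]
is therefore bijective. The first map is onto, so both maps are bijective. In other words $\theta$ is an isomorphism on the kernels of $V$. Now $V$ is locally nilpotent on both sides and surjective on $\cM$. Induction on $k$ shows that $\theta$ is an isomorphism on the kernels of $V^k$, and hence that it is an isomorphism.

The last assertion follows from (\ref{susp}) and Lemma \ref{log}(4).
\end{proof}

\begin{cor}
There are exact sequences of comodules
\begin{gather}
0\longrightarrow\Sigma^{-2}\cO/p\xrightarrow{\ w_1\ }\cM\xrightarrow{\ V\ }\cM\longrightarrow0,\label{Vseq}\\
0\longrightarrow\cM\xrightarrow{\ F\ }\cM\longrightarrow\cM/p\longrightarrow0.\label{Fseq}
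\end{gather}
\end{cor}
\begin{proof}
The first was obtained in the preceding proof. For the second, $F\cM=p\cM$ by definition, and $F$ is injective because the Frobenius of a polynomial algebra is injective.
\end{proof}

By (\ref{Vseq}), $\cM$ is the union of the subcomodules $\ker V^k$, and the successive quotients are copies of $\Sigma^{-2}\cO/p$. We call this the \emph{$V$-filtration}.

\section{The flat dimension of $\cM$}\label{flatsec}
Put $v_0=p$. We say that $v_0,\ldots,v_{d-1}$ is \emph{regular} on a $BP_*$-module $N$ if $v_i$ acts injectively on $N/(v_0,\ldots,v_{i-1})N$ for each $i<d$. For $d=0$ there is no condition.

\begin{theorem}\label{tor}
Let $0\leq d\leq n$, and let $v_0,\ldots,v_{d-1}$ be regular on a $BP_*$-module $N$. Then
\[\Tor_j^{BP_*}(\cO/p,N)=\Tor_j^{BP_*}(\cM,N)=0\qquad\text{for }j>n-d.\]
In particular $\cM$ has flat dimension at most $n$.
\end{theorem}

To prove this we need a smaller presentation of $\cO/p$. By Cartier theory \cite{Ha}, the homomorphisms $\Phi\rightarrow G$ over an $\F$-algebra are the $p$-typical curves $w(t)=\sum^G_{i\geq0}b_it^{p^i}$ for which the curve
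\[\rho(w)=[p]_G(w(t))-_Gw(t^{p^n})=\sum\nolimits^G_{k\geq1}r_kt^{p^k}\]
is zero. Therefore
\[\cO/p=\F[v_1,v_2,\ldots][b_0,b_1,\ldots]/(r_1,r_2,\ldots).\]
The elements $b_i$ and $r_k$ have degree $-2$, and $r_k$ involves only $v_1,\ldots,v_k$ and $b_0,\ldots,b_{k-1}$.

\begin{lemma}\label{fibre}
Let $BP_*\rightarrow\kappa$ be a homomorphism to a field of characteristic $p$ over which $G$ has height $h\leq\infty$, and put $m=\min(h,n)$. In $\kappa[b_0,b_1,\ldots]$ we have $r_1=\cdots=r_{m-1}=0$. Moreover $r_{m+i}$ is the sum of a polynomial in $b_0,\ldots,b_{i-1}$ and of
\[v_hb_i^{p^h}\ \text{ if }h<n,\qquad v_nb_i^{p^n}-b_i\ \text{ if }h=n,\qquad-b_i\ \text{ if }h>n.\]
In particular $r_m,r_{m+1},\ldots$ is a regular sequence.
\end{lemma}
\begin{proof}
Write $w=w'+_Gw''$, where $w'$ involves $b_0,\ldots,b_{i-1}$ and $w''$ begins with $b_it^{p^i}$. Then $\rho(w)=\rho(w')+_G\rho(w'')$. The curve $\rho(w'')$ begins in degree $p^{m+i}$ with the displayed coefficient. This proves the formulas. Each $r_{m+i}$ is, up to a unit, monic of positive degree in $b_i$, which gives regularity.
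\end{proof}

\begin{proof}[Proof of Theorem \ref{tor}]
Lift each $r_k$ to a homogeneous polynomial over $\Zl$ in the same variables. Let $\mathcal K$ be the Koszul complex of $p,r_1,r_2,\ldots$ in $BP_*[b_0,b_1,\ldots]$. We claim that $H_j(\mathcal K\otimes N)=0$ for $j>n-d$.

For $k\geq n$ put $A=\Zl[v_1,\ldots,v_k]$, and let $\mathcal K_k$ be the Koszul complex of $p,r_1,\ldots,r_k$ in $A[b_0,\ldots,b_{k-1}]$. The complex $\mathcal K\otimes N$ is the direct limit of the complexes $\mathcal K_k\otimes_AN$, so it is enough to prove the claim for these.

Let $j$ be the top degree in which $\mathcal K_k\otimes_AN$ has homology, if there is one. Let $\mathfrak p\subset A$ be an associated prime of that homology group, let $c$ be its codimension, and let $\kappa$ be its residue field. Resolve $\kappa$ over the regular local ring $A_{\mathfrak p}$ by the Koszul complex of a regular system of parameters. The homology of
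\begin{equation}\label{kun}
(\mathcal K_k\otimes_AN)\otimes^L_A\kappa\simeq(\mathcal K_k\otimes_A\kappa)\otimes_\kappa(N\otimes_A^L\kappa)
\end{equation}
in degree $j+c$ is then the socle of $H_j(\mathcal K_k\otimes_AN)_{\mathfrak p}$, which is nonzero. In particular $p\in\mathfrak p$, since otherwise the first factor would be acyclic.

Apply Lemma \ref{fibre}, sending $v_i$ to zero for $i>k$. The first factor on the right of (\ref{kun}) has no homology above degree $m$. The elements $v_i$ with $i<\min(m,d)$ are part of a regular system of parameters of $A_{\mathfrak p}$, and they are regular on $N$. So the second factor has no homology above degree $c-\min(m,d)$. Hence $j\leq m-\min(m,d)\leq n-d$, as claimed.

Taking $N=BP_*$ and $d=n$, we see that $\mathcal K$ is a free resolution of $\cO/p$ over $BP_*$. So the claim is the theorem for $\cO/p$. The statement for $\cM$ follows by the $V$-filtration.
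\end{proof}

\section{The cohomology of $\cM$ and the homotopy of $B$}
The second input from topology is the following.

\begin{theorem}[Kashiwabara \cite{Ka1}, see also \cite{St}]\label{kash}
For $k\geq0$ the Morava $K$-theory of the base component of $\Omega^\infty\Sigma^\infty S^{2k}$ is a polynomial algebra on even generators.
\end{theorem}

\begin{theorem}\label{ext}
We have $\Ext^{s,t}(\cM)=0$ for $s>0$ and $t\leq2p-2$. The Hurewicz map $\pi_tB\rightarrow\Prim_t(\cM)$ is an isomorphism for $t\leq2p-3$.
\end{theorem}
\begin{proof}
By Theorem \ref{kash} and Lemma \ref{poly}, $\pi_tB=0$ for odd negative $t$. So if a spectrum $Y$ has cells only in even dimensions $\geq c$, then $B_t(Y)=0$ for odd $t<c$.

Let $W$ be the cofibre of the unit $S\rightarrow BP$. Its cells have even dimensions $\geq2p-2$. For even $t\leq2p-2$ and $s\geq1$ we therefore have exact sequences
\[0\rightarrow B_t(W^{\wedge s})\rightarrow B_t(BP\wedge W^{\wedge s})\rightarrow B_t(W^{\wedge(s+1)})\rightarrow0.\]
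The groups $B_t(BP\wedge W^{\wedge s})$, $s\geq0$, form the cobar complex of $B_*(BP)=\cM$. Together with $B_{t-1}(BP)=0$, these sequences give, for even $t\leq2p-2$,
\[\Ext^{s,t}(\cM)=0\ \ (s\geq2),\qquad\Ext^{1,t}(\cM)=\coker\big(B_t(BP)\rightarrow B_t(W)\big)\cong\pi_{t-1}B.\]
They also show that $\Prim_t(\cM)$ is the kernel of $B_t(BP)\rightarrow B_t(W)$. For even $t\leq2p-4$ this kernel is $\pi_tB$, because $B_{t+1}(W)=0$.

It remains to show that $\Ext^{1,t}(\cM)=0$ for even $t\leq2p-2$. For $t\leq0$ we know this from the vanishing of $\pi_{t-1}B$. We proceed by induction on $t$. If the higher $\Ext$ groups of $\cM$ vanish in degree $t-2$, then by (\ref{Fseq}) so do those of $\cM/p$. Those of $BP_*/p$ vanish in degree $t-2$ because $t-2<2p-2$. Since $\cO/p=BP_*/p\oplus\cM/p$, we get $\Ext^{1,t}(\Sigma^{-2}\cO/p)=0$. The $V$-filtration now gives $\Ext^{1,t}(\cM)=0$.
\end{proof}

\section{Derived Dieudonn\'e modules of a comodule}
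Let $\cC$ be the abelian category of comodules concentrated in nonnegative degrees. We call a comodule \emph{free} if it is free as a $BP_*$-module. Resolutions by free comodules are obtained as in \cite{CS}. Let $BP^{(l)}$ be the $l$-skeleton of $BP$, and let $\mathbb D$ denote Spanier--Whitehead duality.

\begin{lemma}\label{enough}
Every element $y$ of degree $k$ in a comodule $N$ lies in the image of a comodule map $BP_*(\Sigma^k\mathbb DBP^{(l)})\rightarrow N$ for some $l$. If $N\in\cC$, one can take $l=k$, and then the source is in $\cC$. If $N=BP_*X$ with $X$ connective, this map is induced by a map of spectra.
\end{lemma}
\begin{proof}
We have $N_k\cong\Prim_k(BP_*(BP)\otimes N)$. The primitive corresponding to $y$ lies in $BP_*(BP^{(l)})\otimes N$ for some $l$, and for $l=k$ if $N\in\cC$. Its adjoint is the required map. In the topological case, factor $y:S^k\rightarrow BP\wedge X$ through $BP^{(k)}\wedge X$ and take the adjoint.
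\end{proof}

\begin{defi}
Let $N\in\cC$, and let $L_\bullet\rightarrow N$ be a resolution by free comodules in $\cC$. For $t\leq2p-3$ the \emph{derived Dieudonn\'e modules} of $N$ are
\[D_{s,t}(N)=H_s\big(\Prim_t(\cM\otimes L_\bullet)\big).\]
The operators $F$, $V$ and $w_1:D_{s,t}\rightarrow D_{s,t-2}$ act through $\cM$.
\end{defi}

\begin{prop}\label{derived}
The modules $D_{s,t}(N)$ do not depend on the resolution, and they vanish for $s>n$. If $\Tor_j^{BP_*}(\cM,N)=0$ for all $j>0$, then for $t\leq2p-3$ and $s>0$ we have
\[D_{0,t}(N)=\Prim_t(\cM\otimes N),\qquad D_{s,t}(N)=0,\qquad\Ext^{s,t}(\cM\otimes N)=0.\]
\end{prop}
\begin{proof}
By Lemma \ref{enough} and Theorem \ref{tor} there is a resolution
\[0\rightarrow J_n\rightarrow\cdots\rightarrow J_0\rightarrow\cM\rightarrow0\]
by comodules which are flat over $BP_*$. For any integer $s$ let $D'_{s,t}(N)$ be the cohomology, in degree $-s$ and internal degree $t$, of the total cobar complex of $J_\bullet\otimes N$. These functors have long exact sequences, commute with filtered colimits, and vanish for $s>n$. If the higher $\Tor$ groups of $\cM$ and $N$ vanish, then $D'_{s,t}(N)=\Ext^{-s,t}(\cM\otimes N)$.

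Consider the class of those $N\in\cC$ for which $D'_{s,t}(N)=0$ whenever $s<0$ and $t\leq2p-3$. It contains $BP_*$ by Theorem \ref{ext}. It is closed under suspension, extensions, cokernels of monomorphisms and filtered colimits. So it contains $\Sigma^jBP_*/(v_0,\ldots,v_{h-1})$ for all $j,h\geq0$. By Landweber's filtration theorem \cite{La}, every finitely presented object of $\cC$ is a finite extension of such comodules. By Lemma \ref{enough}, every object of $\cC$ is a filtered colimit of finitely presented ones. So the class is all of $\cC$.

Thus for $t\leq2p-3$ the functors $D'_{s,t}$ vanish on $\cC$ when $s<0$, and they vanish on free comodules when $s>0$. They can therefore be computed from any free resolution in $\cC$, which gives $D'_{s,t}=D_{s,t}$. Any two such resolutions receive maps from a third, so the operators are also independent of the choice. All the assertions follow.
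\end{proof}

\begin{lemma}\label{free}
Let $Y$ be a connective CW spectrum whose cellular chain complex has zero differential. Then the Hurewicz map $B_t(Y)\rightarrow\Prim_t(\cM\otimes BP_*Y)$ is an isomorphism for $t\leq2p-3$. It commutes with $F$ and $V$ and takes $e$ to $w_1$.
\end{lemma}
\begin{proof}
The spectrum $BP\wedge Y$ is a wedge of suspensions of $BP$. So $B_*(BP\wedge Y)=\cM\otimes BP_*Y$, and the operators act through $\cM$ as in Theorem \ref{BP}. For a wedge of spheres the lemma is Theorem \ref{ext}.

Suppose it holds for a skeleton $Y'$, and let $Y''$ be the next skeleton. By Proposition \ref{derived}, the functor $\Prim_t(\cM\otimes BP_*(-))$ takes $Y'\rightarrow Y''\rightarrow Y''/Y'$ to a short exact sequence. In particular $B_t(Y')\rightarrow B_t(Y'')$ is injective for all $t\leq2p-3$. So $B_t$ also gives a short exact sequence in this range, and the five lemma applies. Both sides commute with the union of the skeleta.
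\end{proof}

\section{The Hopf algebra $K(n)_*\Omega^\infty X$}
\subsection{Main theorems}
Every infinite loop space is the zeroth space of a connective spectrum, so the following theorem applies to all of them.

\begin{theorem}\label{main}
Let $X$ be a spectrum.
\begin{enumerate}
\item There is a natural isomorphism of Hopf algebras
\[K_*\Omega^\infty X\cong\F[\pi_0X]\otimes H\otimes\Lambda(U).\]
Here $H$ is the irreducible even Hopf algebra with Dieudonn\'e module $B_0(X)$, and $U$ is the image of $e:\pi_1(X)\oplus B_1(X)\rightarrow B_{-1}(X)$, placed in odd degree.
\item If $X$ is connective, there is a strongly convergent spectral sequence of Dieudonn\'e modules $E^r_{s,t}\Rightarrow B_{s+t}(X)$, $s\geq0$, with
\[E^2_{s,t}=D_{s,t}(BP_*X)\qquad\text{for }t\leq2p-3.\]
These groups vanish unless $0\leq s\leq n$. They include all terms of total degree at most $2p-3$ and the sources of all differentials hitting such terms.
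\item If $X$ is an $A_\infty$-module over $BP$, not necessarily connective, there is a strongly convergent spectral sequence of Dieudonn\'e modules
\[\Tor^{BP_*}_{s,t}(\cM,\pi_*X)\Longrightarrow B_{s+t}(X),\]
concentrated in the columns $0\leq s\leq n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) combines (\ref{split}) with Proposition \ref{oddpart}. Part (3) is the K\"unneth spectral sequence \cite{EKMM} of $B\wedge X=(B\wedge BP)\wedge_{BP}X$, together with Theorems \ref{BP} and \ref{tor}.

For (2) put $Z_0=X$. Given a connective $Z_s$, Lemma \ref{enough} provides a wedge $Y_s$ of spectra $\Sigma^k\mathbb DBP^{(k)}$ and a map $Y_s\rightarrow Z_s$ which is onto in $BP$-homology. Let $Z_{s+1}$ be its fibre. It is bounded below and $BP_*Z_{s+1}\subset BP_*Y_s$, so it is connective. The comodules $BP_*Y_s$ form a free resolution of $BP_*X$ in $\cC$.

The fibres of the maps $X\rightarrow\Sigma^{s+1}Z_{s+1}$ form an increasing filtration of $X$ with quotients $\Sigma^sY_s$. It is exhaustive, since the connectivity of $\Sigma^{s+1}Z_{s+1}$ tends to infinity. By Theorem \ref{homology} it gives a strongly convergent spectral sequence with $E^1_{s,t}=B_t(Y_s)$ and $d^r:E^r_{s,t}\rightarrow E^r_{s-r,t+r-1}$. Lemma \ref{free} and Proposition \ref{derived} identify the $E^2$-term.
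\end{proof}

The first case of collapse resembles Landweber's exact functor theorem, but it needs only the first $n$ of his conditions.

\begin{theorem}\label{regular}
Let $X$ be connective, and let $p,v_1,\ldots,v_{n-1}$ be regular on $BP_*X$. Then for $j\geq3-2p$,
\[\cF\big((K_*\uX'_j)^\ev\big)\cong\Prim_{-j}(\cM\otimes BP_*X).\]
On this module $F$ is injective and $V$ is surjective. If in addition $BP_*X$ is even, then in the same range $K_*\uX'_j$ is an exterior algebra for odd $j$, and is even and has no nonzero nilpotent elements for even $j$.
\end{theorem}
\begin{proof}
Put $N=BP_*X$ and $t=-j$. By Theorem \ref{tor} and Proposition \ref{derived}, the spectral sequence is concentrated in the column $s=0$ in the relevant range. This gives the formula.

By Theorem \ref{tor}, the sequences (\ref{Vseq}) and (\ref{Fseq}) remain exact after tensoring with $N$. The second shows that $F$ is injective. Together with Proposition \ref{derived} it also gives $\Ext^{1,t-2}(\cM/p\otimes N)=0$. We have $\Ext^{1,t-2}(N/p)=0$ for reasons of degree. The first sequence now shows that $V$ is onto.

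If $N$ is even, then $B_t(X)=0$ for odd $t\leq2p-3$. The last assertion follows from this, Proposition \ref{oddpart} and the injectivity of $F$.
\end{proof}

In the second case there is no restriction on the torsion in $BP_*X$.

\begin{theorem}\label{sparse}
Let $n<2p-2$. Suppose that $\pi_iX=0$ for $i\leq1$, and that $N=BP_*X$ is concentrated in degrees congruent to a fixed $c$ modulo $2p-2$. Then $K_*\Omega^\infty X\cong H\otimes\Lambda(U)$, where
\[\cF(H)\cong\bigoplus_{s=0}^nD_{s,-s}(N),\qquad U\cong\bigoplus_{s=0}^n\im\big(w_1:D_{s,1-s}(N)\rightarrow D_{s,-1-s}(N)\big).\]
In particular this Hopf algebra depends only on the comodule $BP_*X$.
\end{theorem}
\begin{proof}
Let $\zeta\in\F^\times$ act on Morava $K$-theory in degree $2i$ as multiplication by $\zeta^i$. This gives natural automorphisms of the Hopf algebras $(K_*\uX'_j)^\ev$, and so an action of $\F^\times$ on the theory $B_*$. Identify $\zeta$ with its Teichm\"uller lift. By Lemma \ref{log}(2), the action on $\cM$ is $w(t)\mapsto w(\zeta t)$.

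Since $\Phi$ and $G$ are $p$-typical, $w$ has the form $\sum^Gb_it^{p^i}$. So $w_i=0$ unless $i\equiv1$ modulo $p-1$. Hence $\zeta$ acts on the part of $\cM$ of degree $-2k$ as $\zeta^k$.

In the proof of Theorem \ref{main} we can choose all the $Y_s$ with cells in dimensions congruent to $c$ modulo $2p-2$. For $t\leq2p-3$ the group $E^2_{s,t}$ then vanishes unless $c-t$ is even, and $\zeta$ acts on it as $\zeta^{(c-t)/2}$. So in this range $d^r=0$ unless $2p-2$ divides $r-1$. As $0\leq s\leq n<2p-2$, no differential $d^r$ with $r\geq2$ affects total degrees at most $2p-3$. For the same reason, the nonzero terms of a given total degree carry distinct characters of $\F^\times$. The decomposition into eigenspaces thus gives
\[B_k(X)\cong\bigoplus_{s=0}^nD_{s,k-s}(N),\qquad k\leq2p-3.\]
The operation $e$ induces $w_1$ on the $E^2$-term and multiplies characters by $\zeta$. So it respects these decompositions. Now apply Theorem \ref{main}(1).
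\end{proof}

The bound on the number of columns has a consequence for all connective spectra.

\begin{theorem}\label{filtration}
Let $f$ be a composite of $n+1$ maps of connective spectra, each of which is zero in $BP$-homology. Then for every $j\geq0$ the map of Hopf algebras $K_*(\underline f'_j)$ is trivial. In particular this holds for every map of connective spectra of Adams--Novikov filtration greater than $n$.
\end{theorem}
\begin{proof}
Given a map $X\rightarrow X'$ and a resolution $Y_\bullet$ of $X$, we can resolve $X'$ so that each $Y_s$ is a wedge summand of $Y'_s$. This produces a map of spectral sequences, which on $E^2$ is induced by $BP_*X\rightarrow BP_*X'$. Do this successively for the $n+1$ maps. Each of them strictly lowers the filtration of $B_k$ for $k\leq0$. That filtration has $n+1$ stages, so $B_k(f)=0$ for $k\leq0$. By Proposition \ref{oddpart}, $f$ is zero on the odd primitives as well.
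\end{proof}

\begin{rem}
The bound is sharp. The connecting maps for the cofibrations given by $p,v_1,\ldots,v_{n-1}$ are zero in $BP$-homology. Their composite gives a map from $K(\Z/p,n)$, through $K(\Zl,n+1)$, to a space in the spectrum $BP\langle n-1\rangle$. This map is injective on $K_*$ by \cite{RW2,RWY}.
\end{rem}

\subsection{Examples}
\begin{example}[Eilenberg--Mac Lane spaces]
Apply Theorem \ref{main}(3) to $X=H\Zl$, and put $T_s=\Tor^{BP_*}_s(\cM,\Zl)$. The Koszul complex of Section \ref{flatsec} and Lemma \ref{fibre} with $h=\infty$ show that $\Tor_*^{BP_*}(\cO/p,\Zl)$ is an exterior algebra $\Lambda^*$ over $\F$ on $n-1$ generators of bidegree $(1,-2)$. Its part of positive homological degree is $\Tor_*^{BP_*}(\cM/p,\Zl)$. By the $V$-filtration, $T_s$ is concentrated in internal degree $-2s-2$. For reasons of degree, (\ref{Vseq}) and (\ref{Fseq}) then give exact sequences
\[0\rightarrow\Lambda^s\rightarrow T_s\xrightarrow{\ V\ }T_s\rightarrow0,\qquad0\rightarrow\Lambda^{s+1}\rightarrow T_s\xrightarrow{\ F\ }T_s\rightarrow0.\]
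There is no room for differentials, so $T_{q-1}$ is the Dieudonn\'e module of $K_*K(\Z,q+1)$ for $q\geq1$. There is no exterior factor, because $F$ is onto. Thus the formal group of $K(\Z,q+1)$ is smooth and $p$-divisible, of dimension $\binom{n-1}{q-1}$ and height $\binom{n-1}{q-1}+\binom{n-1}{q}=\binom nq$. This recovers the values in \cite{RW2,BL} without using the Ravenel--Wilson calculation for Eilenberg--Mac Lane spaces.
\end{example}

\begin{example}[The stable mapping class group]
By Madsen and Weiss \cite{MW}, the classifying space of the stable mapping class group is homology equivalent to the base component of $\Omega^\infty\CP^\infty_{-1}$. The spectrum $\CP^\infty_{-1}$ has one cell in each even dimension $\geq-2$. Theorem \ref{regular} applies with $X=\Sigma^2\CP^\infty_{-1}$ and $j=-2$. So at every height and every odd prime, the Morava $K$-theory of the stable mapping class group is even and has no nonzero nilpotent elements. Its Dieudonn\'e module is $\Prim_0(\cM\otimes BP_*\CP^\infty_{-1})$.
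\end{example}

\begin{example}[Topological modular forms]
The ring $MU_*tmf$ is polynomial on even generators over the ring of coefficients of the Weierstrass equation \cite{Ma}. In characteristic $p$ the curves of height greater than $2$ are the cuspidal ones, and they form a locus of codimension $2$. So $p,v_1,v_2$ is regular on $BP_*tmf$. For $n\leq3$ and $j\geq0$, Theorem \ref{regular} shows that the Morava $K$-theory of the $j$th space of $tmf$ is even for even $j$ and exterior for odd $j$, and it gives the Dieudonn\'e modules. This includes $p=3$, where $tmf$ has homotopy in odd degrees.
\end{example}

\begin{rem}
The assumption $p>2$ is needed for the bicommutativity of $K_*\Omega^\infty X$ and for the splitting (\ref{split}). We make no claim about the prime $2$.
\end{rem}

\end{document}
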